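\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\integers{{\mathbb Z}}
\def\naturals{{\mathbb N}}
\def\eps{\varepsilon}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\norm}[1]{\|#1\|}

\begin{document}

\title{Sharp Growth Thresholds for Subcomplete Sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A sequence of positive integers is subcomplete if its subset sums contain an infinite
arithmetic progression. We show that this holds for every set having at least
$\sqrt{2x}-O(1)$ elements up to $x$, and for every multiset having at least $cx$ elements up
to $x$, for any $c>0$. These bounds are optimal, and settle questions of Erd\H{o}s and
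Folkman. The same method gives an integral test for the slowest possible growth of a sequence
in which no term is a sum of distinct earlier terms.
\end{abstract}

\maketitle

\section{Introduction}

Let $A=(a_n)_{n\ge1}$ be a nondecreasing sequence of positive integers. Strictly increasing
sequences will be identified with sets. Write $\Sigma(A)$ for the set of all sums
$\sum_{n\in I}a_n$ with $I$ finite, the empty sum included, and put
\[ A(x)=\#\set{n: a_n\le x},\qquad s_n=a_1+\dots+a_n,\qquad \rho_n=s_{n-1}/a_n. \]
The sequence $A$ is called \emph{subcomplete} if $\Sigma(A)$ contains an infinite arithmetic
progression.

How dense must $A$ be to force subcompleteness? For sets, Erd\H{o}s \cite{erdos62} showed
that $A(x)\ge Cx^{(\sqrt5-1)/2}$ is enough. Folkman \cite{folkman} lowered the exponent to
$\tfrac12+\eps$, and showed that $A(x)\ge x^{1+\eps}$ is enough when repetitions are allowed.
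Hegyv\'ari \cite{hegyvari} and \L uczak and Schoen \cite{luczakschoen} reached
$C\sqrt{x\log x}$ for sets. Szemer\'edi and Vu \cite{sv1},\cite{sv2} found the correct orders
of magnitude: there is a large constant $C$ such that $A(x)\ge C\sqrt x$ suffices for sets,
and $A(x)\ge Cx$ suffices in general. See also Chen \cite{chen}.

The questions raised in \cite{erdos62} and \cite{folkman} are more precise. They ask whether
a set is already subcomplete when $A(x)\ge\sqrt{2x}$, and whether a nondecreasing sequence is
subcomplete when $a_n\le Mn$, however large $M$ may be. See also \cite{erdosgraham} and
\cite[Problems 343, 344]{bloom}. To our knowledge the large constants have not been removed.
We answer both questions.

\begin{theorem}\label{mainthm}
A nondecreasing sequence $A$ of positive integers is subcomplete if either
\begin{enumerate}
\item[(a)] $A$ is strictly increasing and $a_n\le\tfrac12n^2+O(n)$, or
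\item[(b)] $a_n=O(n)$.
\end{enumerate}
For every function $\omega(n)\to\infty$, both statements become false if $O(n)$ is replaced
by $n\,\omega(n)$.
\end{theorem}

Three comments on the statement are in order.
\begin{enumerate}
\item
The bound in (a) is equivalent to $A(x)\ge\sqrt{2x}-O(1)$. The bound in (b) says that
$A(x)\ge cx$ for some $c>0$ and all large $x$.
\item
No subset sum lies strictly between $s_{n-1}$ and $a_n$. Thus $A$ is not subcomplete if
$a_n-s_{n-1}$ is unbounded above. This old observation is the source of the constant
$\sqrt2$. Theorem~\ref{thm:beyond} shows that once this obstruction is removed, by asking that
$\rho_n$ be large, sparser sets are subcomplete as well.
\item
The proofs in \cite{sv1},\cite{sv2} pass through deep theorems on progressions in
$\Sigma(F)$ for finite $F$, and the large constants enter there. We neither use nor recover
those theorems. The present argument is self-contained, and exploits the hypothesis at many
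scales at once.
\end{enumerate}

The central idea comes from Christ's work \cite{christ} on near equality in the Riesz-Sobolev
inequality. There the triangle inequality in $L^1$ is used to show that a sum of superlevel
sets of a convolution of indicator functions lies in another superlevel set, after which
Freiman's theorem identifies a superlevel set as nearly an interval. We apply this scheme to
the autocorrelation of a set of subset sums. The same subadditivity has a long history in the
study of subset sums, in the work of Erd\H{o}s and Heilbronn \cite{erdosheilbronn},
Olson \cite{olson}, and Conlon, Fox and Pham \cite{cfp}. The merging of progressions in
Corollary~\ref{cor:merge} is modeled on a step in \cite{sv1}. The use of several
subsequences whose subset sums have bounded gaps follows Bergelson and Simmons
\cite{bergelsonsimmons}, who reduce completeness to a Diophantine condition by a dynamical
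argument. Their criterion has recently been developed further by Fan \cite{fan}.

Call a function $h:\naturals\to[1,\infty)$ \emph{admissible} if it is nondecreasing and
$h(n)=n^{o(1)}$. The dividing line in the next two results is the condition
\begin{equation}\label{eq:diverge} \sum_{n=1}^\infty\frac1{n\,h(n)}=\infty. \end{equation}

\begin{theorem}\label{thm:beyond}
A strictly increasing sequence $A$ of positive integers is subcomplete if either
\begin{enumerate}
\item[(a)] $a_n=O(n^2\log n)$ and $\rho_n\to\infty$, or
\item[(b)] $a_n=O(n^2h(n))$ for an admissible $h$ satisfying \eqref{eq:diverge}, and
$\rho_n\ge n^\delta$ for some $\delta>0$ and all large $n$.
\end{enumerate}
Statement {\rm(a)} becomes false if $n^2\log n$ is multiplied by any $\omega(n)\to\infty$.
Statement {\rm(b)} is false for every admissible $h$ which violates \eqref{eq:diverge}.
\end{theorem}

A set of positive integers will be called \emph{sum-free} if none of its elements is a sum
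of two or more distinct elements. Erd\H{o}s \cite{erdoslapok} began the study of the growth of
such sets, and asked how small their gaps can be; in particular, whether $a_{n+1}-a_n<n$ is
possible \cite{erdos98}, \cite[Problem 876]{bloom}. Following work of Deshouillers, Erd\H{o}s
and Melfi \cite{dem}, \L uczak and Schoen \cite{luczakschoen} proved that a sum-free set has
$A(x)\le C\sqrt{x\log x}$ for arbitrarily large $x$, and constructed sum-free sets with
$A(x)\ge\sqrt x\,(\log x)^{-1/2-\eps}$ for all large $x$. We locate the threshold.

\begin{theorem}\label{thm:sumfree}
Let $h$ be admissible. If \eqref{eq:diverge} holds, then no infinite sum-free set satisfies
$a_n=O(n^2h(n))$. If \eqref{eq:diverge} fails, then some infinite sum-free set satisfies
$a_n-a_{n-1}\le n\,h(n)$ for all large $n$.
\end{theorem}

For instance, every infinite sum-free set obeys
\[ \limsup_{n\to\infty}\frac{a_n-a_{n-1}}{n\log n\log\log n}=\infty,\qquad
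\liminf_{x\to\infty}A(x)\Big(\frac{\log x\log\log x}{x}\Big)^{1/2}=0. \]

The argument has four steps. (i) Adjoining terms to a set of subset sums cannot raise its
density above $1$, so many terms lie in a high superlevel set of its autocorrelation.
(ii) Sums of those terms lie in a slightly lower superlevel set. (iii) Such sums fill out a
long progression, and progressions arising at different scales can be merged. (iv) A set which
is nearly invariant under a sufficiently long progression yields an infinite progression of
subset sums. The examples which show sharpness are collected in \S\ref{section:examples}.

\section{On increments of density}\label{section:increments}

Fix a Banach limit, and for $E\subset\integers$ let $\mu(E)$ be its value on the sequence
$N^{-1}|E\cap[1,N]|$. Then $\mu$ is a finitely additive, translation invariant probability
measure, defined on all subsets of $\integers$. We will integrate only functions which take
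finitely many values. For $t\ge0$ define the superlevel set
\begin{equation} S_t(E)=\set{y\in\integers:\ \mu\big(E\cap(E+y)\big)\ge\mu(E)-t}. \end{equation}
Thus $y\in S_t(E)$ if and only if replacing $E$ by $E\cup(E+y)$ raises its density by at most $t$.

\begin{lemma}\label{lemma:gaps}
Let $g\in\naturals$, and let $B=(b_k)_{k\ge1}$ be a sequence of positive integers such that
$b_k\le g+\sum_{i<k}b_i$ for every $k$. Then consecutive elements of $\Sigma(B)$ differ by at
most $g$. In particular, $\mu(\Sigma(B))\ge1/g$.
\end{lemma}

\begin{proof}
The set $X_k=\Sigma(b_1,\dots,b_k)$ has least element $0$ and greatest element
$b_1+\dots+b_k$. Since $X_k=X_{k-1}\cup(X_{k-1}+b_k)$ and $b_k\le g+\max X_{k-1}$, induction
shows that consecutive elements of $X_k$ differ by at most $g$.
\end{proof}

Suppose now that $\rho_n\to\infty$. Divide $A$ into four subsequences $B,B',C,D$ according to
the residue of the index modulo $4$, with $C=(a_{4n})_{n\ge1}$. Because $A$ is nondecreasing,
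the terms which precede $a_n$ in its own subsequence satisfy
\begin{equation}\label{eq:predecessors}
a_{n-4}+a_{n-8}+\cdots\ \ge\ \tfrac14(s_{n-1}-3a_n)\ \ge\ (\tfrac14\rho_n-1)\,a_n.
\end{equation}
By Lemma~\ref{lemma:gaps}, there is therefore $g\in\naturals$ such that
\begin{equation}\label{eq:g} \mu(\Sigma(B))\ge1/g,\qquad\mu(\Sigma(B'))\ge1/g. \end{equation}

For $j\ge1$ let $C_j$ consist of the terms $a_{4n}$ with $2^j<n\le2^{j+1}$, and put
$f_j=2^{j-1}$. Thus $C_j$ has $2f_j$ terms, none exceeding $a_{2^{j+3}}$. Define
\[ E_0=\Sigma(B),\qquad E_j=E_{j-1}+\Sigma(C_j),\qquad\eta_j=\mu(E_j)-\mu(E_{j-1}). \]
The sets $E_j$ increase and are contained in $\Sigma(B\cup C)$, and
\begin{equation}\label{eq:budget} \sum_{j=1}^\infty\eta_j\le1. \end{equation}
This notation will be retained in \S\S\ref{section:preliminary} and \ref{section:conclusion}.

\begin{lemma}\label{lemma:greedy}
For each $j\ge1$ there are a set $E'_j$ with $E_{j-1}\subset E'_j\subset E_j$, and a
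subsequence $F_j$ of $C_j$ with $f_j$ terms, such that every term of $F_j$ belongs to
$S_{\eta_j/f_j}(E'_j)$.
\end{lemma}

\begin{proof}
Start with $E=E_{j-1}$ and perform the following step $f_j$ times. Among the terms of $C_j$
not yet used, choose a term $c$ for which $\mu(E\cup(E+c))$ is largest, and replace $E$ by
$E\cup(E+c)$. All sets so obtained lie in $E_j$. Hence some step raises the density by at most
$\eta_j/f_j$. Let $E'_j$ be the set $E$ at the start of that step. At least $f_j$ terms are
then unused, and by maximality each of them lies in $S_{\eta_j/f_j}(E'_j)$.
\end{proof}

\section{Additive structure of superlevel sets of correlations}

For positive integers $d,L$ write $P(d,L)=\set{id: i\in\integers,\ |i|\le L}$.
The next statement takes the place that Freiman's theorem occupies in \cite{christ}.

\begin{proposition}\label{prop:sums}
Let $x\in\naturals$, let $F$ be a set of $f\ge1$ integers in $[1,x]$, and let $d=\gcd F$.
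Then $d\le x/f$, and every element of $P(d,x)$ is a sum of at most $7x/f$ elements of
$F\cup(-F)$, with repetitions allowed.
\end{proposition}

The proof, by reduction to a finite cyclic group, is given in \S\ref{section:sums}.
Repetitions are of course forbidden in a subset sum. They do no harm inside a superlevel set,
because of the following form of Christ's inclusion.

\begin{lemma}\label{lemma:inclusion}
Let $E\subset E'\subset\integers$ and $t,u\ge0$. Then $0\in S_t(E)=-S_t(E)$, and
\begin{gather}
\label{eq:inclusion} S_t(E)+S_u(E)\subset S_{t+u}(E),\\
\label{eq:enlarge} S_t(E)\subset S_{t+\mu(E'\setminus E)}(E').
\end{gather}
\end{lemma}

\begin{proof}
By translation invariance, $y\in S_t(E)$ if and only if
$\mu(E\bigtriangleup(E+y))\le2t$. This condition is symmetric in $y$, and
\eqref{eq:inclusion} is the triangle inequality
\[ \mu\big(E\bigtriangleup(E+y+z)\big)\le\mu\big(E\bigtriangleup(E+y)\big)
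+\mu\big((E+y)\bigtriangleup(E+y+z)\big). \]
For \eqref{eq:enlarge}, note that $(E'+y)\setminus E'$ is contained in the union of
$(E+y)\setminus E$ and $(E'\setminus E)+y$.
\end{proof}

Proposition~\ref{prop:sums} and \eqref{eq:inclusion} together give the following.

\begin{corollary}\label{cor:progression}
If $S_t(E)$ contains $f\ge1$ distinct integers from $[1,x]$, where $x\in\naturals$, then
$P(d,x)\subset S_{7tx/f}(E)$ for some positive integer $d\le x/f$.
\end{corollary}

Progressions found at different scales can be combined. The errors add, while the result
retains the greatest of the lengths and has the greatest common divisor as its difference.

\begin{corollary}\label{cor:merge}
Let $G_1\subset\dots\subset G_m\subset\integers$. Let $d_r,L_r$ be positive integers with
$d_1\le L_1\le L_2\le\dots\le L_m$ and $d_{r+1}\le L_r$ for $r<m$. Suppose that
$P(d_r,L_r)\subset S_{t_r}(G_r)$ for $1\le r\le m$. Then
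\[ P(d,L_m)\subset S_t(G_m),\quad\text{where } d=\gcd(d_1,\dots,d_m),\quad
t=\sum_{r=1}^mt_r+\mu(G_m\setminus G_1). \]
\end{corollary}

\begin{proof}
We use induction on $m$, the case $m=1$ being the hypothesis. Let
$e=\gcd(d_1,\dots,d_{m-1})$. By the inductive hypothesis and \eqref{eq:enlarge},
$P(e,L_{m-1})\subset S_{t-t_m}(G_m)$.

Let $0\le i\le L_m$. Since $d=\gcd(e,d_m)$, we may write $id=ve+ud_m$ with integers $u,v$
such that $0\le v<d_m$. Then $v\le L_{m-1}$. Moreover $-e\le u\le i$, and $e\le d_1\le L_m$,
so $|u|\le L_m$. Thus $id\in P(e,L_{m-1})+P(d_m,L_m)$, which is contained in $S_t(G_m)$ by
\eqref{eq:inclusion}. Negative $i$ follow by symmetry.
\end{proof}

\section{A preliminary criterion for subcompleteness}\label{section:preliminary}

The subsequences $B'$ and $D$ have not yet been used. The first converts approximate
invariance into an exact finite progression, and the second prolongs that progression.

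\begin{proposition}\label{prop:criterion}
Suppose that $\rho_n\to\infty$, and let $g$ be as in \eqref{eq:g}. Suppose that there are a set
$E$ with $\Sigma(B)\subset E\subset\Sigma(B\cup C)$, and positive integers $d,\ell$, such that
\begin{gather}
\label{eq:H1} P(d,2\ell)\subset S_{1/(3g^2)}(E),\\
\label{eq:H2} \rho_n\ge16d^2\quad\text{whenever } a_n>\ell.
\end{gather}
Then $A$ is subcomplete.
\end{proposition}

\begin{lemma}\label{lemma:exact}
If \eqref{eq:H1} holds, then $E+\Sigma(B')$ contains an arithmetic progression with difference
$d$ and with $\ell+1$ terms.
\end{lemma}

\begin{proof}
For $z\in\integers$ let $N(z)$ be the number of $i\in[0,2\ell]$ for which $z+id\notin E$. Then
\[ \int_EN\,d\mu=\sum_{i=1}^{2\ell}\mu\big(E\setminus(E-id)\big)\le\frac{2\ell}{3g^2}. \]
Since $\mu(E)\ge1/g$, some $z\in E$ has $N(z)\le2\ell/(3g)$.

By \eqref{eq:g} and averaging, there is $z'\in\integers$ such that $z'+i'd\in\Sigma(B')$ for at
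least $(\ell+1)/g$ values of $i'\in[0,\ell]$. This number exceeds $N(z)$. So for each
$i\in[\ell,2\ell]$, one of these values $i'$ satisfies $z+(i-i')d\in E$. Hence
$z+z'+id\in E+\Sigma(B')$ for all $i\in[\ell,2\ell]$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:criterion}]
Write $D=(b_1,b_2,\dots)$. Among any $d$ integers, some nonempty subcollection has sum
divisible by $d$. For each $k\ge1$ let $y_k$ be such a sum, formed from
$b_{(k-1)d+1},\dots,b_{kd}$. Then $b_{(k-1)d+1}\le y_k\le d\,b_{kd}$. We claim that
\begin{equation}\label{eq:extend} y_k\le\ell d+y_1+\dots+y_{k-1}. \end{equation}
This is clear if $b_{kd}\le\ell$. Otherwise \eqref{eq:H2} and \eqref{eq:predecessors} give
$\sum_{i<kd}b_i\ge3d^2b_{kd}$. For $u\ge2$, the number $y_u$ is at least the average of the
$d$ terms from which $y_{u-1}$ was formed. Therefore
\[ \sum_{u<k}y_u\ \ge\ \frac1d\sum_{i\le(k-2)d}b_i\ \ge\ \frac{3d^2-2d}{d}\,b_{kd}
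\ \ge\ d\,b_{kd}\ \ge\ y_k, \]
which proves \eqref{eq:extend}.

Let $Q\subset\Sigma(B\cup B'\cup C)$ be the progression furnished by Lemma~\ref{lemma:exact}.
By \eqref{eq:extend} and induction, $Q+\Sigma(y_1,\dots,y_k)$ is a progression with difference
$d$, running from $\min Q$ to $\max Q+y_1+\dots+y_k$. All these progressions lie in $\Sigma(A)$,
and their union is infinite.
\end{proof}

\section{Conclusion of the proofs of subcompleteness}\label{section:conclusion}

\begin{proof}[Proof of Theorem~\ref{mainthm}(b)]
If $A$ is bounded, then some value is repeated infinitely often, and all its positive multiples
lie in $\Sigma(A)$. Otherwise $s_n/n\to\infty$, and so $\rho_n\to\infty$.

Choose $M\in\naturals$ with $a_n\le Mn$ for all $n$. Let $d_j$ be any term of $F_j$, and let
$L_j=2^{j+4}M$. Then $d_j\le2^{j+3}M$, so $d_j\le L_j$ and $d_{j+1}\le L_j$. By
Lemma~\ref{lemma:greedy} and \eqref{eq:inclusion},
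\[ P(d_j,L_j)\subset S_{32M\eta_j}(E'_j). \]
By \eqref{eq:budget} we may fix $J$ so that $(32M+1)\sum_{j\ge J}\eta_j\le1/(3g^2)$. For every
$J'\ge J$, Corollary~\ref{cor:merge}, applied to the indices $J,\dots,J'$, gives
\eqref{eq:H1} with $E=E'_{J'}$, $\ell=L_{J'}/2$, and some $d\le d_J$. As $J'\to\infty$, the
difference $d$ stays bounded while $\ell\to\infty$. So \eqref{eq:H2} holds for large $J'$, and
Proposition~\ref{prop:criterion} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:beyond}(a) and (b)]
In case (a) put $h(n)=\log(3n)$. In both cases $\rho_n\to\infty$, and $a_n\le Mn^2h(n)$ for some
$M\ge1$ and all $n$. Set
\[ h_j=h(2^{j+3}),\qquad x_j=\lceil64M4^jh_j\rceil. \]
The terms of $F_j$ are distinct and lie in $[1,x_j]$. By Lemma~\ref{lemma:greedy} and
Corollary~\ref{cor:progression}, there are positive integers $d_j\le x_j/f_j$ and a constant
$K=K(M)$ such that
\begin{equation}\label{eq:scale}
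d_j\le K2^jh_j,\qquad P(d_j,x_j)\subset S_{Kh_j\eta_j}(E'_j).
\end{equation}

The errors $h_j\eta_j$ need not be summable, so we use only some of the scales. Let $I_r$ be the
set of integers $j$ with $(4/3)^r\le j<(4/3)^{r+1}$, and let
\[ H_r=\sum_{j\in I_r}\eta_j,\qquad W_r=\sum_{j\in I_r}h_j^{-1}. \]
Only large $r$ will be considered. Choose $j_r\in I_r$ to minimize $h_j\eta_j$. Then
$h_{j_r}\eta_{j_r}\le H_r/W_r$. Since $j_{r+1}<\tfrac{16}9j_r$ and $h_j=2^{o(j)}$,
\[ \max(d_{j_r},d_{j_{r+1}})\le4^{j_r}\le x_{j_r}. \]
Corollary~\ref{cor:merge} can therefore be applied to the indices $j_r,\dots,j_{r'}$, for any
$r'\ge r$. It shows that \eqref{eq:H1} holds with $E=E'_{j_{r'}}$, with
$\ell=\lfloor x_{j_{r'}}/2\rfloor$, and with some $d\le4^{j_r}$, provided that
\begin{equation}\label{eq:error}
K\sum_{u=r}^{r'}\frac{H_u}{W_u}+\sum_{u\ge r}H_u\le\frac1{3g^2}.
\end{equation}
It remains to arrange \eqref{eq:error} and \eqref{eq:H2} simultaneously. Recall that
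$\sum_uH_u\le1$.

In case (a) we have $h_j=O(j)$, so $W_u$ is bounded below by a positive constant. Hence there is
a fixed $r$ for which \eqref{eq:error} holds for all $r'\ge r$. As $r'\to\infty$, $d$ stays
bounded and $\ell\to\infty$, so \eqref{eq:H2} eventually holds.

In case (b), fix $m$ with $(4/3)^{m-1}\ge1+7/\delta$, and take $r'=r+m$. Because $h$ is
nondecreasing and $|I_{u+1}|\le2|I_u|$ for large $u$, we have $W_{u+1}\le2W_u$. Thus
\[ \sum_{u=r}^{r+m}\frac{H_u}{W_u}\le2^m\,\frac{H_r+\dots+H_{r+m}}{W_{r+m}}. \]
The numerators on the right are summable in $r$. The denominators are not, by
\eqref{eq:diverge} and Cauchy condensation. So the ratio tends to $0$ along a subsequence, and
\eqref{eq:error} holds for arbitrarily large $r$.

For such an $r$ put $N=4^{j_r}$. Since $j_{r+m}\ge(4/3)^{m-1}j_r$, we have $d\le N$ and
$\ell\ge N^{7/\delta}$. If $r$ is large and $a_n>\ell$, then $n\ge\ell^{1/3}$, because
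$a_n\le n^{2+o(1)}$. Consequently $\rho_n\ge\ell^{\delta/3}\ge N^{7/3}\ge16d^2$, which is
\eqref{eq:H2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}(a)]
The sequence $a_n-n$ is nonnegative and nondecreasing. If it is bounded, then $A$ contains all
large integers. So suppose that it tends to infinity. The hypothesis gives
$s_{n-1}-a_n\ge\sum_{i<n}(a_i-i)-O(n)$, whence
\begin{equation}\label{eq:slack} (s_{n-1}-a_n)/n\to\infty. \end{equation}
This is the only place at which the constant $\tfrac12$ is used.

If $\rho_n\to\infty$, then Theorem~\ref{thm:beyond}(a) applies. Otherwise $\rho_k$ is bounded
along an infinite sequence of indices $k$. For these $k$ and $m=\lfloor(k-1)/4\rfloor$ we have
$2m\,a_{2m}\le s_{k-1}=O(m^2)$. So there is $K$ such that $a_{2m}\le Km$ for infinitely many $m$.

For such an $m$ consider the disjoint pairs $(a_{m+2i-1},a_{m+2i})$, $1\le i\le m/2$. Their
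differences have sum at most $Km$, so if $m\ge5$, at least $m/5$ of them have difference at most
$5K$. Hence there is a fixed $d\le5K$ such that, for infinitely many of these $m$, at least
$m/(25K)$ of the pairs have difference exactly $d$.

The residues modulo $d$ which occur infinitely often in $A$ generate a subgroup
$e\integers/d\integers$, where $e\mid d$. Fix $N$ so large that $e\mid a_n$ for all $n>N$, and that
$\Sigma(a_1,\dots,a_N)$ meets every residue class in this subgroup. By \eqref{eq:slack},
\[ g_0=\max_{n>N}\big(a_n-(s_{n-1}-s_N)\big) \]
is finite. Fix $\ell$ with $\ell d\ge s_N+g_0$. Now choose $m>N$ as above, so large that there are
$\ell$ pairs with difference $d$, and that
\begin{equation}\label{eq:absorb} s_{n-1}-a_n\ge s_N+2\ell Km\quad\text{for all }n>m. \end{equation}
Let $F$ be the union of $\ell$ such pairs, and let $u$ be the sum of their smaller members.
Then $e\mid u$, and $\Sigma(F)$ contains $u,u+d,\dots,u+\ell d$. By the choice of $N$, the set
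$\Sigma(F)+\Sigma(a_1,\dots,a_N)$ contains every multiple of $e$ in $[u+s_N,u+\ell d]$, an
interval of length at least $g_0$.

Let $A'$ consist of the terms $a_n\notin F$ with $n>N$. Each of them exceeds the sum of its
predecessors in $A'$ by at most $g_0$. For $n\le m$ this is the definition of $g_0$. For $n>m$ it
follows from \eqref{eq:absorb}, since the elements of $F$ have sum at most $2\ell Km$. By
Lemma~\ref{lemma:gaps}, $\Sigma(A')$ is an infinite set of multiples of $e$ which contains $0$ and
has gaps at most $g_0$. Therefore $\Sigma(A)$ contains every multiple of $e$ from $u+s_N$ onward.
\end{proof}

\section{On sum-free sets}

A progression of subset sums need not contain any element of $A$, so subcompleteness does not by
itself prevent $A$ from being sum-free. We must also control residues. Let $\nu(q)\in[0,\infty]$
denote the number of terms of $A$ not divisible by $q$. The next lemma rests on the disjoint
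translates used by Erd\H{o}s \cite{erdoslapok}.

\begin{lemma}\label{lemma:translates}
Let $A$ be an infinite sum-free set with $a_n\le n^{2+o(1)}$. Then $\rho_n\ge n^{1/3}$ for all
large $n$, and $\nu(q)>q^{1.1}$ for all large $q$.
\end{lemma}

\begin{proof}
Let $b_1,\dots,b_t\in A$ be distinct multiples of $q$ with sum at most $x$, and let $Z$ be the
set of all other multiples of $q$ in $A\cap[1,x]$. The sets $Z+b_1+\dots+b_i$, $0\le i\le t$, are
pairwise disjoint, since a common element of two of them would give a relation
$z=z'+b_{i+1}+\dots+b_j$ with $z,z'\in Z$. They consist of multiples of $q$ in $[1,2x]$. Hence
\begin{equation}\label{eq:translates} A(x)\le\nu(q)+t+\frac{2x}{qt}. \end{equation}

First take $q=1$ and $t=\lfloor x^{0.3}\rfloor$, with $x$ large. This is permissible because
$s_t\le t^{3+o(1)}\le x$. It gives $A(x)=O(x^{0.7})$, so $a_n\ge n^{1.4}$ for large $n$. Thus
$\rho_n\ge n^{0.4-o(1)}$.

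Next suppose that $q$ is large and $\nu(q)\le q^{1.1}$. Take $t=\lceil q^{1.1}\rceil$ and
$x=q^{3.4}$. Among $a_1,\dots,a_{2t}$ there are $t$ multiples of $q$, and their sum is at most
$t^{3+o(1)}\le x$. Now \eqref{eq:translates} gives $A(x)=O(q^{1.3})$. This contradicts
$A(x)\ge x^{1/2-o(1)}=q^{1.7-o(1)}$.
\end{proof}

We also need a standard covering fact; compare \cite{cfp}.

\begin{lemma}\label{lemma:cover}
Suppose that for every $p\ge2$, the set $R\subset\naturals$ has at least $p-1$ elements not
divisible by $p$. Then $\Sigma(R)$ meets every residue class to every modulus.
\end{lemma}

\begin{proof}
Fix $d$, let $X=\Sigma(R)+d\integers$, and let $p\integers$, with $p\ge1$, be the group of
translations preserving $X$. Suppose that $p\ge2$. Choose distinct $r_1,\dots,r_{p-1}\in R$ not
divisible by $p$, and put $X_i=\Sigma(r_1,\dots,r_i)+p\integers$. If $X_{i+1}=X_i$, then $X_i$ is
invariant under translation by $r_{i+1}$. So is $X=X_i+\Sigma(R\setminus\set{r_1,\dots,r_i})$,
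which is impossible. Each step therefore adds a residue class modulo $p$, and
$X\supset X_{p-1}=\integers$. This contradicts $p\ge2$. Hence $p=1$ and $X=\integers$.
\end{proof}

\begin{proof}[Proof of the first assertion of Theorem~\ref{thm:sumfree}]
Suppose that \eqref{eq:diverge} holds, and that $A$ is sum-free with $a_n=O(n^2h(n))$. Since
$\nu(1)=0$, Lemma~\ref{lemma:translates} shows that $8q-\nu(q)$ attains a finite maximum, at some
$q_0\ge1$. Then
\[ \nu(pq_0)-\nu(q_0)\ge8(p-1)\quad\text{for all }p\ge2. \]
Discard the finitely many elements of $A$ which are not divisible by $q_0$, and divide the rest by
$q_0$. The resulting set $A^*$ is sum-free. For every $p\ge2$ it has at least $8(p-1)$ elements not
divisible by $p$.

Place each element of $A^*$ in a set $R$ independently with probability $\tfrac12$. By Hoeffding's
inequality, the hypothesis of Lemma~\ref{lemma:cover} fails with probability at most
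$\sum_{p\ge2}e^{-(p-1)}<1$. Almost surely, for all large $n$, at least $n/3$ of the first $n$
elements of $A^*$ lie outside $R$. Fix an $R$ with both properties. List $A^*\setminus R$ in
increasing order, and deal its elements alternately into two sets $A'$ and $A''$.

For large $n$, the $n$-th element of $A'$ is at most $a_{7n}=O(n^2h(7n))$. The function
$n\mapsto h(7n)$ is admissible and satisfies \eqref{eq:diverge}. Since $A'$ is sum-free,
Lemma~\ref{lemma:translates} supplies the remaining hypothesis of Theorem~\ref{thm:beyond}(b).
Thus $\Sigma(A')$ contains an infinite progression. By Lemma~\ref{lemma:cover},
$\Sigma(A'\cup R)$ then contains all sufficiently large integers. In particular it contains an
element of $A''$, so $A^*$ is not sum-free. This is a contradiction.
\end{proof}

\section{Examples}\label{section:examples}

The first construction below goes back to \cite{erdos62}. The other two keep $a\theta$ close to
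an integer for an irrational $\theta$, a device found in
\cite{cassels},\cite{dem},\cite{luczakschoen}. We write $\{y\}$ for the fractional part of $y$,
and $\norm{y}$ for its distance to $\integers$. If $\sum_n\norm{a_n\theta}<\tfrac12$ with $\theta$
irrational, then $A$ is not subcomplete, since the image of an infinite progression under
multiplication by $\theta$ is dense modulo $1$.

\begin{proof}[Sharpness in Theorem~\ref{mainthm}]
Choose indices $0=k_1<k_2<\cdots$ recursively. Put $a_{k_i+1}=v_i=s_{k_i}+i$. Continue up to the
index $k_{i+1}$ with consecutive integers in case (a), and with the constant value $v_i$ in case
(b). Then $\Sigma(A)$ omits the interval $(s_{k_i},s_{k_i}+i)$ for every $i$, so $A$ is not
subcomplete.

For $n\le k_{i+1}$ we have $a_n\le n+v_i$ in case (a), and $a_n\le v_i$ in case (b). Hence for
$k_{i+1}<n\le k_{i+2}$ we have $a_n\le\tfrac12n^2+(v_i+i+2)n$ and $a_n\le(v_i+i+2)n$ respectively.
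It suffices to take $k_{i+1}$ so large that $\omega(n)\ge v_i+i+2$ for all $n>k_{i+1}$.
\end{proof}

\begin{proof}[The second assertion of Theorem~\ref{thm:sumfree}, and sharpness in
Theorem~\ref{thm:beyond}(b)]
Let $0<\eps<\tfrac14$. There is a convergent $p/q$ of $\sqrt2$ with $4/\eps\le q\le12/\eps$. For
$1\le i\le q$ the points $i\sqrt2$ lie within $1/q$ of the points $ip/q$, which are equally
spaced modulo $1$. Therefore any $q$ consecutive integers include an $a$ with
$\{a\sqrt2\}\in[\eps,2\eps)$.

Suppose that \eqref{eq:diverge} fails. Put $\eps_n=\min\big(\eps_0,12/(nh(n))\big)$, with
$\eps_0>0$ so small that $\sum_{n\ge1}\eps_n<\tfrac14$. Set $a_0=0$, and let $a_n$ be the least
integer exceeding $a_{n-1}$ with $\{a_n\sqrt2\}\in[\eps_n,2\eps_n)$. Then
$a_n-a_{n-1}\le12/\eps_n=nh(n)$ for large $n$.

The fractional parts $\{a_n\sqrt2\}$ have sum less than $\tfrac12$, so $A$ is not subcomplete.
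Since $\eps_n$ is nonincreasing, any sum $y$ of two or more terms preceding $a_n$ has
$\{y\sqrt2\}\ge2\eps_n$, and so $y\ne a_n$. Thus $A$ is sum-free. Finally $a_n=O(n^2h(n))$, and
$\rho_n\ge n^{1/3}$ for large $n$ by Lemma~\ref{lemma:translates}.
\end{proof}

\begin{proof}[Sharpness in Theorem~\ref{thm:beyond}(a)]
Let $\gamma_k=100^{-k}$. By choosing large partial quotients, we obtain an irrational $\theta$ whose
convergents $p_k/q_k$, $k\ge1$, satisfy $q_k\ge\gamma_k^{-2}$, $q_{k+1}\ge q_k^4$, and
$\omega(n)\ge15/\gamma_k$ for all $n\ge q_k^{1/5}$. For a given $k$ abbreviate $q=q_k$, $Q=q_{k+1}$,
$\gamma=\gamma_k$, and set
\[ M=\lfloor(\gamma Q)^{1/2}\rfloor,\qquad
r_m=\Big\lceil\Big(\frac{\gamma q}{m\log q}\Big)^{1/2}\Big\rceil\quad(1\le m\le M). \]
For each such $m$, place in $A$ the $r_m$ integers $a\in[mq,(m+1)q)$ for which $ap_k$ is congruent
modulo $q$ to one of $0,\dots,r_m-1$. All of these lie in $[q,Q)$.

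Since $|\theta-p_k/q|<1/(qQ)$, each of them has $\norm{a\theta}\le(r_m-1)/q+(m+1)/Q$. We have
$r_m\le q$ always, $r_m=1$ for $m\ge q$, and $r_m(r_m-1)\le2\gamma q/(m\log q)$. So stage $k$
contributes to $\sum_n\norm{a_n\theta}$ at most
\[ \sum_{m<q}\frac{2\gamma}{m\log q}+\frac{q^3+2M^2}{Q}\le7\gamma. \]
Therefore $A$ is not subcomplete.

Let $2q\le x<2Q$. If $m=\lfloor x/q\rfloor\le M$ then $A(x)\ge(m-1)r_{m-1}$, and otherwise
$A(x)\ge M$. In both cases $A(x)^2\ge\gamma x/(3\log x)$. Take $x=a_n$, with $n$ large. Since
$\gamma\ge x^{-1/2}$, we obtain $n\ge a_n^{1/5}\ge q^{1/5}$, and then
$a_n\le15\gamma^{-1}n^2\log n\le\omega(n)n^2\log n$.

If $a_n\in[mq,(m+1)q)$ with $2\le m\le M$, then $s_{n-1}\ge\tfrac12m(m-1)qr_{m-1}$, so
$\rho_n\ge\tfrac13(\gamma q/\log q)^{1/2}$. If $a_n\in[Q,2Q)$, then $s_{n-1}\ge\tfrac12qM^2$, so
$\rho_n\ge\gamma q/16$. Both lower bounds tend to infinity with $k$. Hence $\rho_n\to\infty$.
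\end{proof}

\section{Proof of Proposition~\ref{prop:sums}}\label{section:sums}

We reduce modulo the largest element, as in the proof by Lev and Smeliansky
\cite{levsmeliansky} of Freiman's theorem. A crude bound on a diameter then suffices.

\begin{proof}[Proof of Proposition~\ref{prop:sums}]
The set $F$ consists of $f$ distinct multiples of $d$ in $[1,x]$, so $d\le x/f$. Let
$F'=\set{c/d:c\in F}$ and $y=\max F'$. Then $\gcd F'=1$ and $f\le y\le x$. Let $U$ be the image of
$F'\cup(-F')$ in $\integers/y\integers$. It is a symmetric generating set which contains $0$.
Moreover $|U|\ge f$, because the elements of $F'$ are distinct modulo $y$.

Let $k$ be the diameter of the Cayley graph determined by $U$, and let $z_0,\dots,z_k$ be a shortest
path between two vertices at distance $k$. The sets $z_{3i}+U$, for $0\le3i\le k$, are pairwise
disjoint; if two of them met, their centers would be at distance at most $2$. Hence
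$(\lfloor k/3\rfloor+1)f\le y$, and so $k\le3y/f$.

Now let $|i|\le x$. There is a sum $\sigma$ of at most $k$ elements of $F'\cup(-F')$ with
$\sigma\equiv i\pmod y$. Since $|\sigma|\le ky$, we have $i=\sigma+uy$ with $|u|\le k+x/y$. As
$y\in F'$, this expresses $i$ as a sum of at most
\[ 2k+\frac xy\le\frac{6y}f+\frac xy\le\frac{7x}f \]
elements of $F'\cup(-F')$. Multiplying by $d$ gives the required representation of $id$.
\end{proof}

\end{document}
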